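\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title{Nearly Tight Bounds for the Path-Colour Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $r(G)$ be the largest chromatic number of a subgraph of $G$ induced by the vertices of a path. Questions of Erd\H{o}s and Hajnal, and of Gy\'{a}rf\'{a}s, ask how far $r(G)$ controls $\chi(G)$. Randerath and Schiermeyer showed that $\chi(G)/r(G)=O(\log n)$ for graphs of order $n$, while Cameron and Clow constructed graphs in which this ratio approaches $3/2$.

We give a nearly tight answer in terms of the order $p$ of a longest path. Every graph with an edge satisfies $\chi(G)\le (r(G)+2)\log_2 p$. Conversely, for every $\varepsilon>0$ there is a constant $r$ such that, for all large $p$, some graph with no path on more than $p$ vertices has $r(G)\le r$ and $\chi(G)\ge(\log p)^{1-\varepsilon}$. A positive power of $\log p$ is already attained with $r=9$. So the question of Erd\H{o}s and Hajnal on odd cycles has a negative answer, and by almost the largest possible margin.

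In terms of the order, we prove that the maximum of $\chi(G)/r(G)$ is $O(\log n/\log\log n)$ and $\Omega(\sqrt{\log n/\log\log n})$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

A path or cycle in a graph $G$ \emph{spans} the subgraph of $G$ induced by its vertices. Following Cameron and Clow \cite{CC}, we write $r(G)$ for the largest chromatic number of a subgraph spanned by a path. A graph of large chromatic number must contain long paths and long odd cycles \cite{EH}. The following problem of Erd\H{o}s and Hajnal, recorded by Gy\'{a}rf\'{a}s \cite{Gy}, asks whether one of them must also witness that the chromatic number is large.

\begin{problem}\label{prob:EH}
If every odd cycle of $G$ spans an $r$-colourable subgraph, is $\chi(G)$ bounded by a function of $r$?
\end{problem}

Gy\'{a}rf\'{a}s \cite{Gy} proposed paths as an easier setting, and conjectured that graphs with $r(G)\le3$ have bounded chromatic number. Randerath and Schiermeyer \cite{RS} proved that a graph on $n\ge2$ vertices satisfies
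\begin{equation}\label{eq:RS}
\chi(G)\le r(G)\,\lceil \log_{8/7} n\rceil .
\end{equation}
In the other direction, Cameron and Clow \cite{CC} constructed graphs with $r(G)\le r$ and $\chi(G)\ge\lfloor 3r/2\rfloor-1$, and conjectured that $\chi(G)/r(G)$ is unbounded. Chen \cite{Chen} studied the additive gap in Problem~\ref{prob:EH}, showing that its maximum over graphs of order $n$ lies between $n^{1/6-o(1)}$ and $\sqrt{6n}$. The ratio tends to $1$ in Chen's examples.

These results leave the ratio anywhere between a constant and a logarithm. We show that the logarithm is close to the truth.

\subsection{Our Results}

Let $p(G)$ be the number of vertices in a longest path of $G$. This is a natural scale for the problem, since $r(G)$ only involves subgraphs on at most $p(G)$ vertices. All logarithms are to base $2$ unless indicated. Our main theorem is the following.

\begin{theorem}\label{thm:main}
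Let $j$ be a positive integer. For all sufficiently large $p$ there is a graph $G$ with $r(G)\le 9^j$, $p(G)\le p$, and
\[
\chi(G)\ge\Big(\frac{\log p}{18j\log\log p}\Big)^{1-(15/16)^j}.
\]
\end{theorem}

The exponent tends to $1$ as $j$ grows. It cannot exceed $1$, because the order of the graph in \eqref{eq:RS} can be replaced by the length $c(G)$ of a longest cycle.

\begin{theorem}\label{thm:upper}
If $G$ has a cycle, and every cycle of $G$ spans an $r$-colourable subgraph, then $\chi(G)\le (r+2)\log c(G)$.
\end{theorem}

Let $h_r(p)$ be the largest chromatic number of a graph $G$ with $r(G)\le r$ and $p(G)\le p$. The vertex set of a cycle is also the vertex set of a path, so the two theorems combine as follows.

\begin{corollary}\label{cor:tight}
For every $\varepsilon>0$ there is an $r_0$ such that, for all $r\ge r_0$ and all sufficiently large $p$,
\[
(\log p)^{1-\varepsilon}\le h_r(p)\le (r+2)\log p .
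\]
\end{corollary}

The same bounds hold in the setting of Problem~\ref{prob:EH}, with $2r+2$ in place of $r+2$. Indeed, an even cycle either spans a bipartite graph or has a chord which splits it into two odd cycles. The case $j=1$ of Theorem~\ref{thm:main} already shows that Problem~\ref{prob:EH} has a negative answer, and that the conjecture of Cameron and Clow is true. We make no claim about lower bounds for $3\le r\le 8$, a range which includes the value in Gy\'{a}rf\'{a}s' conjecture.

We also obtain bounds in terms of the order. The next theorem improves \eqref{eq:RS}, and shows that the largest ratio is polynomial in $\log n$.

\begin{theorem}\label{thm:order}
Every graph $G$ of order $n$ satisfies $\chi(G)\log\chi(G)\le 8\,r(G)\log n$. Moreover, the maximum of $\chi(G)/r(G)$ over all graphs of order $n$ is
\[
O\Big(\frac{\log n}{\log\log n}\Big)\qquad\text{and}\qquad\Omega\Big(\sqrt{\frac{\log n}{\log\log n}}\,\Big).
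\]
\end{theorem}

In this lower bound $r(G)$ grows with $n$. When it is held constant we have the following.

\begin{theorem}\label{thm:order-fixed}
For every fixed positive integer $j$ there are graphs $G$ of order $n$ with $r(G)\le 9^j$ and $\chi(G)=\Omega\big((\log\log n/\log\log\log n)^j\big)$.
\end{theorem}

Our graphs are built from trees of copies of a smaller graph, as are the twincut graphs of Bonnet, Bourneuf, Duron, Geniet, Thomass\'{e} and Trotignon \cite{twincut}. A path can visit only a few of the subtrees below any one copy. We give each vertex a \emph{type}, which is a vertex of a small, locally sparse graph $F$, and only add edges between adjacent types. Since $F$ has no large independent set, the chromatic number grows. On the other hand, once one colour class is set aside, the added edges spanned by a path split into a bipartite graph and a graph of small treewidth. The second graph maps to $F$, and this forces it to be $4$-colourable. It is enough for $F$ to have polynomial size, which is what keeps the paths short.

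Section~\ref{sec:upper} contains the upper bounds. In Section~\ref{sec:construction} we construct a sequence of graphs $G_t$. We bound their chromatic number in Section~\ref{sec:global} and study their paths in Section~\ref{sec:paths}. The lower bounds are deduced in Section~\ref{sec:lower}, and Section~\ref{sec:future} lists some problems.

\subsection{Notation and preliminaries}

Graphs are finite and simple, and colourings are proper. We write $|G|$ for the order of $G$ and $\alpha(G)$ for its independence number. A vertex set is \emph{connected} if it induces a connected subgraph. If the edges of a graph are covered by an $a$-colourable subgraph and a $b$-colourable subgraph, then pairs of colours give an $ab$-colouring of the graph.

An \emph{$m$-system} in $G$ is a subgraph $L$ which is the union of at most $m$ vertex-disjoint paths. Let $r_m(G)$ and $p_m(G)$ be the maxima of $\chi(G[V(L)])$ and $|V(L)|$, respectively, over all $m$-systems $L$ in $G$. Both are non-decreasing in $m$, and $r_1(G)=r(G)$ and $p_1(G)=p(G)$.

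A \emph{tree-decomposition} of a graph assigns a set of vertices, called a \emph{bag}, to each node of a tree. Every edge must lie in a bag, and the nodes whose bags contain a given vertex must form a non-empty subtree.

The upper bounds use the following theorem of Nguyen. The lower bounds are self-contained.

\begin{theorem}[Theorem~1.2 of \cite{Nguyen}]\label{thm:nguyen}
Let $k\ge1$ be an integer. Every graph $G$ with $\chi(G)\ge\frac{49}{16}k$ has a $(k+1)$-connected subgraph with chromatic number at least $\chi(G)-2k+2$.
\end{theorem}

\section{Upper Bounds}\label{sec:upper}

Theorem~\ref{thm:upper} holds because deleting a longest cycle from a $3$-connected graph at least halves the length of a longest cycle.

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
We use induction on $c(G)$. As $G$ has a cycle, $r\ge2$, and so
\[
(r+2)\log c(G)\ge\tfrac32(r+2)\ge r+4 .
\]
Hence we may assume $\chi(G)\ge r+5\ge7$. By Theorem~\ref{thm:nguyen}, $G$ has a $3$-connected subgraph $H$ with $\chi(H)\ge\chi(G)-2$. Let $C$ be a longest cycle of $H$ and let $H'=H-V(C)$. Then $\chi(H')\ge\chi(G)-r-2\ge3$, so $H'$ has a cycle. Let $C'$ be a longest one.

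By Menger's theorem, $H$ has three disjoint paths from $C$ to $C'$ with no internal vertex on either cycle. Any two of these paths form a cycle with the arcs of $C$ and $C'$ that contain the ends of the third. Each edge of $C\cup C'$ lies in two of the three resulting cycles. Thus $3|C|>2|C|+2|C'|$, and so $c(H')<c(G)/2$. By induction,
\[
\chi(G)\le r+2+(r+2)\log c(H')\le(r+2)\log c(G).\qedhere
\]
\end{proof}

For Theorem~\ref{thm:order} we need a cycle which breaks a prescribed vertex set into small pieces. The next lemma is a variant of a theorem of Veldman \cite{Veldman}, which extends the Chv\'{a}tal--Erd\H{o}s theorem \cite{CE}. The proof adapts their exchange argument.

\begin{lemma}\label{lem:hit}
Let $G$ be $\kappa$-connected, where $\kappa\ge2$. Let $\mathcal F$ be a family of non-empty connected vertex sets, no $\kappa+1$ of which are pairwise disjoint. Then some cycle of $G$ meets every member of $\mathcal F$.
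\end{lemma}

\begin{proof}
Suppose not. For a cycle $C$, call a component of $G-V(C)$ \emph{bad} if it contains a member of $\mathcal F$. Choose $C$ to minimize the largest order $\lambda$ of a bad component and, subject to this, the number of bad components of order $\lambda$. Let $Q$ be a bad component of order $\lambda$, and let $N(Q)\subseteq V(C)$ be its set of neighbours. Call a connected set \emph{large} if it has at least $\lambda$ vertices and contains a member of $\mathcal F$. For $Y\subseteq V(C)\setminus N(Q)$, let $\widehat Y$ be the union of $Y$ and all components of $G-V(C)$ with a neighbour in $Y$. Note that $\widehat Y$ is disjoint from $Q$.

\medskip
\noindent\underline{Claim:} If a cycle $C'$ meets $Q$, and $Y=V(C)\setminus V(C')$ is disjoint from $N(Q)$, then $G[\widehat Y]$ has a large component.
\medskip

Each component of $G-V(C')$ lies in $\widehat Y$ or in a component of $G-V(C)$. If the claim fails, then each large component of $G-V(C')$ lies in a bad component of $G-V(C)$. By the definition of $\lambda$ it equals that component, which has order $\lambda$ and is not $Q$. This contradicts the choice of $C$. \hfill$\diamond$
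\medskip

Let $x_1,\dots,x_h$ be the vertices of $N(Q)$ in cyclic order on $C$. We have $h\ge2$ since $G$ is $2$-connected. Let $I_i$ be the set of internal vertices of the arc from $x_i$ to $x_{i+1}$, with indices modulo $h$. Replace this arc by a path through $Q$. The claim shows that $\widehat{I_i}$ is large, and in particular that $I_i\neq\emptyset$. Hence $N(Q)$ is a vertex cut, so $h\ge\kappa$.

Let $J_i$ be the shortest initial segment of $I_i$ for which $\widehat{J_i}$ is large. Each of $Q,\widehat{J_1},\dots,\widehat{J_h}$ contains a member of $\mathcal F$, so $\widehat{J_i}$ meets $\widehat{J_j}$ for some $i\ne j$. Thus there is a path $R$ from some $a\in J_i$ to some $b\in J_j$ with no internal vertex on $C$. Any such path avoids $Q$. Let $Y_i$ be the part of $J_i$ strictly before $a$, and $Y_j$ the part of $J_j$ strictly before $b$. Choose $R$, allowing a single edge, to minimize $|Y_i|+|Y_j|$. Then $\widehat{Y_i}$ and $\widehat{Y_j}$ are disjoint and have no edge between them. Neither is large, by the choice of $J_i$ and $J_j$.

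Now go from $x_i$ through $Q$ to $x_j$, backwards along $C$ to $a$, along $R$ to $b$, and forwards along $C$ to $x_i$. This cycle meets $Q$, and the vertices of $C$ that it omits are those of $Y_i\cup Y_j$. This contradicts the claim.
\end{proof}

\begin{proof}[Proof of the upper bounds in Theorem~\ref{thm:order}]
Write $\chi=\chi(G)$ and $r=r(G)$. The inequality $\chi\log\chi\le 8r\log n$ is clear if $\chi\le8$, so suppose $\chi>8$. Let $\kappa=\lfloor\chi/4\rfloor+1$. Theorem~\ref{thm:nguyen} gives a $\kappa$-connected subgraph $H$ with $\chi(H)>\chi/2$.

We show by induction on $i\ge0$ that $\chi(H[X])\le ir$ whenever $X\subseteq V(H)$ and $|X|<(\kappa+1)^i$. For $i=0$ the set $X$ is empty. For $i\ge1$, apply Lemma~\ref{lem:hit} in $H$ to the connected subsets of $X$ with at least $(\kappa+1)^{i-1}$ vertices. The resulting cycle $C$ spans an $r$-colourable graph, and each component of $H[X\setminus V(C)]$ is $(i-1)r$-colourable by induction.

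Since $n\ge\kappa+1>\chi/4+1\ge\sqrt\chi$, it follows that
\[
\frac\chi2<r\Big(\frac{\log n}{\log(\kappa+1)}+1\Big)\le\frac{2r\log n}{\log(\kappa+1)}\le\frac{4r\log n}{\log\chi}.
\]
Finally, the ratio $z=\chi/r$ satisfies $z\log z\le z\log\chi\le8\log n$, so $z=O(\log n/\log\log n)$.
\end{proof}

\section{Constructing $G_t$}\label{sec:construction}

The construction has three stages. Throughout, $k$ is an integer larger than a suitable absolute constant, and $N=k^{14}$. The first stage supplies the graph of types, by a random argument going back to Erd\H{o}s \cite{Erdos}.

\begin{lemma}\label{lem:F}
There is a graph $F$ on $N$ vertices such that $\alpha(F)\le N/(2k)$, and every non-empty set $X$ of at most $k^2$ vertices induces fewer than $3|X|/2$ edges.
\end{lemma}

\begin{proof}
Include each edge independently with probability $\rho=k^{-12}$, and let $a=\lceil N/(2k)\rceil$. The expected number of independent sets of size $a$ is at most
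\[
(eN/a)^a e^{-\rho a(a-1)/2}\le\big(2ek\cdot e^{1-k/4}\big)^a=o(1).
\]
Let $1\le x\le k^2$ and $y=\lceil 3x/2\rceil$. The expected number of sets of size $x$ inducing at least $y$ edges is at most
\[
N^x\Big(\frac{ex^2}{2y}\Big)^y\rho^y\le N^x(x\rho)^y\le k^{14x}k^{-15x}=k^{-x}.
\]
The sum of these bounds over $x$ is also $o(1)$, so a suitable $F$ exists.
\end{proof}

Fix such a graph $F$. Every subgraph of $F$ on at most $k^2$ vertices is $2$-degenerate.

The second stage is a general operation, modelled on \cite{twincut}. Let $A$ and $Z$ be graphs with $|A|\ge2$, and let $D\ge1$. A \emph{word} is a sequence of at most $D$ vertices of $A$, possibly empty and possibly with repetitions. It is \emph{full} if it has length $D$. The \emph{prefixes} of a word are its non-empty initial segments, so a non-empty word is a prefix of itself. A \emph{depth-$D$ extension of $A$ by $Z$} is any graph formed as follows.
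\begin{itemize}
\item For each word $\sigma$ which is not full, take a copy $A^\sigma$ of $A$. We identify the copy of $v\in V(A)$ in $A^\sigma$ with the word $\sigma v$. In this way every non-empty word is a vertex.
\item For each full word $\sigma$, take a copy $Z^\sigma$ of $Z$, and add any set of edges between $Z^\sigma$ and the prefixes of $\sigma$.
\end{itemize}
All of these copies are disjoint, and there are no other edges. The extension has at most $|A|^D(|Z|+2)$ vertices.

For a word $\sigma$, let $V_\sigma$ be the set of vertices in the copies $A^\tau$ and $Z^\tau$, over all words $\tau$ that begin with $\sigma$, including $\tau=\sigma$. Every vertex outside $V_\sigma$ with a neighbour in $V_\sigma$ is a prefix of $\sigma$. If $\sigma$ is not full, then $V_\sigma$ is the disjoint union of $V(A^\sigma)$ and the sets $V_{\sigma v}$ for $v\in V(A)$. Given a system $L$, we call a word $\sigma$ \emph{active} if $L$ meets $V_\sigma$.

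\begin{lemma}\label{lem:extension}
Let $L$ be an $m$-system in a depth-$D$ extension of $A$ by $Z$. Then
\begin{enumerate}[(a)]
\item the intersection of $L$ with each copy $A^\sigma$ or $Z^\sigma$ is an $(m+D)$-system, and
\item each copy $A^\sigma$ has at most $2(m+D)$ active vertices.
\end{enumerate}
\end{lemma}

\begin{proof}
Deleting the prefixes of $\sigma$ from $L$ leaves at most $m+D$ paths, each inside $V_\sigma$ or disjoint from it. So $L[V_\sigma]$ is an $(m+D)$-system, which proves (a) when $\sigma$ is full.

Suppose $\sigma$ is not full. The only vertex of $V_\sigma\setminus V_{\sigma v}$ that can have a neighbour in $V_{\sigma v}$ is $\sigma v$. Therefore a path inside $V_\sigma$ which meets $V_{\sigma v}$ has an end in $V_{\sigma v}$. Counting the ends of the paths of $L[V_\sigma]$ gives (b). It also follows that a path inside $V_\sigma$ with both ends in $A^\sigma$ lies entirely in $A^\sigma$. So each path of $L[V_\sigma]$ meets $A^\sigma$ in a subpath or not at all, which gives (a).
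\end{proof}

In the third stage we define the graphs $G_t$. Fix an integer $q\ge1$ and a graph $B$ with $\chi(B)\ge q$, and let
\[
D=kqN=qk^{15}\qquad\text{and}\qquad T=2k+1 .
\]
Let $G_1$ be the disjoint union of $N$ copies of $B$, one for each vertex $y$ of $F$. The vertices in the copy for $y$ have \emph{type} $y$. For $1\le t<T$, let $G_{t+1}$ be the following depth-$D$ extension of $A=G_t$ by $Z=G_1$. Every vertex keeps the type that it has in its copy. For each full word $\sigma$, a vertex of $Z^\sigma$ is joined to a prefix of $\sigma$ exactly when their types are adjacent in $F$.

The vertices in the copies $Z^\sigma$ are the \emph{new vertices} of $G_{t+1}$. An edge from a new vertex to a prefix is a \emph{new link}, and the prefix is its \emph{head}. The graph $G_1$ has no links. The \emph{links} of $G_{t+1}$ are its new links together with the links of the copies $A^\sigma$, which keep their heads.

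Thus $V(G_t)$ is partitioned into copies of $B$, which we call \emph{cells}. Every edge either lies in a cell or is a link, and the ends of a link have types that are adjacent in $F$.

\section{Colouring $G_t$}\label{sec:global}

Here we show that the construction multiplies our lower bound on the chromatic number by $k$. We measure progress by counting how many colours appear on each type.

\begin{theorem}\label{thm:chromatic}
$\chi(G_T)>kq$.
\end{theorem}

\begin{proof}
Given a colouring, the \emph{label} of a vertex is the pair consisting of its type and its colour. We claim that, for $1\le t\le T$, every $kq$-colouring of $G_t$ has at least $tqN/2$ distinct labels. There are only $kqN<TqN/2$ possible labels, so this proves the theorem.

Every colouring of $G_1$ has at least $qN$ labels, since $\chi(B)\ge q$. Now let $t<T$, assume the claim for $G_t$, and take a $kq$-colouring of $G_{t+1}$. We build a full word one letter at a time, starting from the empty word. If the prefixes of the current word $\tau$ have fewer than $tqN/2$ distinct labels, then by induction some vertex $\tau v$ of $A^\tau$ has a label not among them, and we append $v$. Otherwise we append any letter. As $D\ge tqN/2$, we obtain a full word $\sigma$ whose prefixes have a set $\Gamma$ of at least $tqN/2$ labels.

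Let $\Delta$ be the set of labels in $Z^\sigma$, so that $|\Delta|\ge qN$. Fix a colour $a$. If $(y,a)\in\Gamma$ and $(y',a)\in\Delta$, then $y$ and $y'$ are not adjacent in $F$, since otherwise some new link would have both ends coloured $a$. Hence $\{y:(y,a)\in\Gamma\cap\Delta\}$ is independent in $F$. Summing over the colours gives $|\Gamma\cap\Delta|\le kq\,\alpha(F)\le qN/2$. Therefore
\[
|\Gamma\cup\Delta|\ge \frac{tqN}{2}+qN-\frac{qN}{2}=\frac{(t+1)qN}{2}.\qedhere
\]
\end{proof}

\section{Colouring Traceable Subgraphs of $G_t$}\label{sec:paths}

We first show that a graph of small treewidth which maps to $F$ is $4$-colourable. This phenomenon underlies the width lower bound of Atserias and Dalmau \cite{AD} for approximate graph colouring. The version we need has a short proof.

\begin{lemma}\label{lem:width}
Suppose a graph $H$ has a homomorphism $f$ to $F$, and a tree-decomposition whose bags have size at most $k^2/4$. Then $\chi(H)\le4$.
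\end{lemma}

\begin{proof}
Call $Y\subseteq V(F)$ \emph{closed} if no vertex outside $Y$ has two neighbours in $Y$. The empty set is closed, and so is the intersection of two closed sets. We make two observations.

First, every set $X\subseteq V(F)$ with $|X|\le k^2/4$ lies in a closed set of size at most $k^2$. To see this for $X\neq\emptyset$, repeatedly add a vertex with two neighbours in the current set. After $3|X|$ steps we would have $4|X|\le k^2$ vertices inducing at least $6|X|$ edges, contrary to Lemma~\ref{lem:F}. So the process stops earlier.

Second, if $Y$ is closed, $Y\subseteq Y'$ and $|Y'|\le k^2$, then every $4$-colouring of $F[Y]$ extends to $F[Y']$. Indeed, each vertex of $Y'\setminus Y$ has at least three colours not used by its neighbours in $Y$, and $F[Y'\setminus Y]$ is $2$-degenerate.

For each node $z$ of the decomposition, with bag $X_z$, choose a closed set $Y_z\supseteq f(X_z)$ of size at most $k^2$. Root the tree. Working down from the root, choose a $4$-colouring $\phi_z$ of each $F[Y_z]$ so that $\phi_z$ agrees with $\phi_{z'}$ on $Y_z\cap Y_{z'}$ whenever $z'$ is the parent of $z$. This is possible because $Y_z\cap Y_{z'}$ is closed.

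Give $v\in V(H)$ the colour $\phi_z(f(v))$, where $z$ is any node with $v\in X_z$. These nodes form a subtree, so the colour does not depend on $z$. Every edge of $H$ lies in a bag and is mapped to an edge of $F$, so the colouring is proper.
\end{proof}

For the rest of this section, fix integers $m\ge1$ and $M\ge2T(m+TD)$. For a system $L$ in $G_t$, let $S(L)$ be the set of heads of links with both ends in $V(L)$. These links need not be edges of $L$.

The next lemma is the main step. It uses the distinction between heavy and light children in a tree, as in Sleator and Tarjan \cite{ST}. The set $U$ is there to carry the induction.

\begin{lemma}\label{lem:split}
Let $1\le t\le T$. Let $L$ be an $(m+(T-t)D)$-system in $G_t$, and let $U\subseteq V(L)$ satisfy $|U|\le2(T-t)(m+TD)$. Then the links with both ends in $U\cup S(L)$ can be partitioned into sets $E_1$ and $E_2$ such that
\begin{enumerate}
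\item the graph $(V(G_t),E_1)$ is bipartite, and
\item the graph $(V(G_t),E_2)$ has a tree-decomposition with bags of size at most $1+(t-1)\log M$.
\end{enumerate}
\end{lemma}

\begin{proof}
The case $t=1$ is trivial, since $G_1$ has no links. Suppose the lemma holds for some $t<T$, and let $L$ and $U$ satisfy its hypotheses in $G_{t+1}$. Let $X=U\cup S(L)$.

Consider a copy $A^\sigma$ of $G_t$, and let $L^\sigma$ be its intersection with $L$. Let $U^\sigma$ be the set of vertices of $L^\sigma$ that are active or belong to $U$. By Lemma~\ref{lem:extension}, $L^\sigma$ is an $(m+(T-t)D)$-system, and
\[
|U^\sigma|\le|U|+2(m+TD)\le2(T-t)(m+TD).
\]
If a new link has both ends in $V(L)$, then its head is active. Hence
\[
X\cap V(A^\sigma)\subseteq U^\sigma\cup S(L^\sigma).
\]
Apply the induction hypothesis to $L^\sigma$ and $U^\sigma$. We use the resulting partition to place each link of $A^\sigma$ with both ends in $X$ into $E_1$ or $E_2$.

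It remains to place the new links. No new vertex is the head of a link, so every new vertex in $X$ belongs to $U$. For a word $\sigma$, let $\mu(\sigma)$ be the number of new vertices in $U\cap V_\sigma$. If $\sigma$ is not full, then $\mu(\sigma)=\sum_v\mu(\sigma v)$. In each copy $A^\sigma$ choose one vertex $\sigma v$ maximizing $\mu(\sigma v)$ and call it \emph{heavy}. The other vertices of $A^\sigma$ are \emph{light}, and each light vertex $\sigma v$ has $\mu(\sigma v)\le\mu(\sigma)/2$. Writing $\Lambda(\sigma)$ for the set of light prefixes of $\sigma$, we deduce that
\begin{equation}\label{eq:light}
|\Lambda(\sigma)|\le\log|U|\le\log M\qquad\text{whenever }\mu(\sigma)\ge1 .
\end{equation}
Put a new link with both ends in $X$ into $E_1$ if its head is heavy, and into $E_2$ if its head is light.

\medskip
\noindent\underline{Claim 1:} The graph $(V(G_{t+1}),E_1)$ is bipartite.
\medskip

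In each $A^\sigma$, take a $2$-colouring which is proper on the edges of $E_1$ in that copy. By exchanging the colours if necessary, we may assume that the unique heavy vertex of $A^\sigma$ has colour $1$. Give every new vertex colour $2$. Each new link in $E_1$ then has one end of each colour. \hfill$\diamond$

\medskip
\noindent\underline{Claim 2:} The graph $(V(G_{t+1}),E_2)$ has a tree-decomposition with bags of size at most $1+t\log M$.
\medskip

If $\sigma$ is not full, let $\mathcal T_\sigma$ be the tree-decomposition on $V(A^\sigma)$ given by induction. If $\sigma$ is full, let $\mathcal T_\sigma$ be any tree with one singleton bag for each vertex of $Z^\sigma$. For each non-empty word $\sigma v$, join one node of $\mathcal T_{\sigma v}$ to a node of $\mathcal T_\sigma$ whose bag contains $\sigma v$. This produces a single tree. Finally, for each word $\sigma$ with $\mu(\sigma)\ge1$, add $\Lambda(\sigma)$ to every bag of $\mathcal T_\sigma$. By \eqref{eq:light}, all bags have size at most $1+t\log M$.

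Every edge of $E_2$ inside a copy $A^\sigma$ lies in a bag. Any other edge of $E_2$ joins a vertex of $U$ in some $Z^\sigma$ to a vertex of $\Lambda(\sigma)$. Then $\mu(\sigma)\ge1$, so this edge lies in a bag of $\mathcal T_\sigma$.

Only light vertices were added to bags, so it remains to check the subtree condition for a light vertex $\tau$. It was added to all bags of $\mathcal T_\sigma$ for precisely those words $\sigma$ which begin with $\tau$ and have $\mu(\sigma)\ge1$. If $\sigma$ is such a word, then so is every prefix of $\sigma$ that begins with $\tau$. So these trees, if there are any, form a subtree containing $\mathcal T_\tau$. As $\mathcal T_\tau$ is attached to one of the original bags containing $\tau$, the condition holds. \hfill$\diamond$
\medskip

The two claims complete the induction.
\end{proof}

We can now bound both the chromatic number spanned by a system and its order.

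\begin{theorem}\label{thm:paths}
If $12\log M\le k$, then
\[
r_m(G_T)\le9\,r_{m+TD}(B)\qquad\text{and}\qquad p_m(G_T)\le M^{T(D+1)}\,p_{m+TD}(B).
\]
\end{theorem}

\begin{proof}
Let $L$ be an $m$-system in $G_T$. Applying Lemma~\ref{lem:extension}(a) at most $T-1$ times, and noting that the cells of $G_1$ have no edges between them, we see that $L$ meets every cell in an $(m+TD)$-system.

Apply Lemma~\ref{lem:split} with $t=T$ and $U=\emptyset$. The bags in the decomposition for $E_2$ have size at most $1+2k\log M\le3k\log M\le k^2/4$. Sending each vertex to its type is a homomorphism from $(V(G_T),E_2)$ to $F$, so this graph is $4$-colourable by Lemma~\ref{lem:width}. Since $E_1$ forms a bipartite graph, we can assign $8$ colours to $S(L)$ so that no link is monochromatic. Every link with both ends in $V(L)$ has its head in $S(L)$, so we may give a ninth colour to all of $V(L)\setminus S(L)$. Thus the links of $G_T[V(L)]$ form a $9$-colourable graph. The remaining edges lie in cells and form an $r_{m+TD}(B)$-colourable graph. This proves the first inequality.

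For the second, let $b_t$ be the largest number of cells met by an $(m+(T-t)D)$-system in $G_t$. Then $b_1\le N\le M^{D+1}$. Consider an $(m+(T-t-1)D)$-system in $G_{t+1}$. If $\sigma v$ is active then so is $\sigma$, so by Lemma~\ref{lem:extension}(b) there are at most $1+M+\dots+M^D\le M^{D+1}$ active words. The system meets $A^\sigma$ or $Z^\sigma$ only if $\sigma$ is active. By Lemma~\ref{lem:extension}(a), it follows that $b_{t+1}\le M^{D+1}\max\{b_t,N\}$. Hence $L$ meets at most $M^{T(D+1)}$ cells, and it has at most $p_{m+TD}(B)$ vertices in each.
\end{proof}

\section{Lower Bounds}\label{sec:lower}

The next lemma collects what we have proved in a form that can be iterated. Under iteration the gains in chromatic number multiply, while the costs in the logarithm of the path length only add.

\begin{lemma}\label{lem:amplify}
Let $k,q,P$ be positive integers such that $k$ is sufficiently large, $qk^{16}\le P$, and $36\log P\le k$. For every graph $B$ with $\chi(B)\ge q$ there is a graph $G$ such that, for all $1\le m\le P^2$,
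\begin{enumerate}
\item $\chi(G)\ge kq$,
\item $r_m(G)\le9\,r_{m+3P}(B)$,
\item $\log p_m(G)\le9P\log P+\log p_{m+3P}(B)$, and
\item $\log(2|G|)\le P^{3k}\log(2|B|)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $G=G_T$, so that (1) follows from Theorem~\ref{thm:chromatic}. We have
\[
T(D+1)=(2k+1)(qk^{15}+1)\le3P\qquad\text{and}\qquad 2T(m+TD)\le6k(P^2+3P)\le P^3 .
\]
So Theorem~\ref{thm:paths} applies with $M=P^3$, giving (2) and (3). Finally, $|G_{t+1}|\le|G_t|^D(|G_1|+2)\le|G_t|^P$. Hence $\log|G|\le P^{2k}\log(N|B|)$, which implies (4) since $N\le P$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $x$ be an integer that is large in terms of $j$, and set
\[
P=x^{16^j},\qquad q_i=x^{16^j-15^i16^{j-i}}\quad(0\le i\le j),\qquad k_i=x^{15^{i-1}16^{j-i}}\quad(1\le i\le j).
\]
Then $q_0=1$, and for $1\le i\le j$ we have $q_i=k_iq_{i-1}$, $q_{i-1}k_i^{16}=P$, and $k_i\ge x\ge36\log P$.

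Let $B_0=K_1$, and obtain $B_i$ from $B_{i-1}$ by Lemma~\ref{lem:amplify} with parameters $k_i,q_{i-1},P$. Use the conclusions of that lemma for $B_i$ with $m=1+3(j-i)P\le P^2$. Since $r_m(K_1)=p_m(K_1)=1$ for every $m\ge1$, we get
\[
\chi(B_j)\ge q_j=P^{1-(15/16)^j},\qquad r(B_j)\le9^j,\qquad\log p(B_j)\le9jP\log P .
\]

Given a sufficiently large $p$, take the largest $x$ for which $9jP\log P\le\log p$. Then $p(B_j)\le p$. Replacing $x$ by $x+1$ at most doubles $P$, and $2P\le\log p$. Therefore
\[
\log p<18jP\log(2P)\le18jP\log\log p,
\]
which gives the required bound on $\chi(B_j)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:order-fixed}]
Run the same iteration with $k_i=k$, $q_i=k^i$ and $P=k^{j+15}$, where $k$ is large in terms of $j$. Then $\chi(B_j)\ge k^j$ and $r(B_j)\le9^j$. By Lemma~\ref{lem:amplify}(4), $\log\log(2|B_j|)\le3j(j+15)k\log k$. So $|B_j|\le n$ for some $k=\Omega(\log\log n/\log\log\log n)$, and we add isolated vertices to reach order $n$.
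\end{proof}

To make the ratio large in terms of the order, we instead keep the graph $A$ small and iterate on $Z$.

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:order}]
Since $\chi(F)\ge2k$, there is an induced subgraph $A$ of $F$ with $\chi(A)=k$. Any set of at most $k^2$ vertices of $A$ induces a $3$-colourable graph. Let $H_1=A$. Let $H_{i+1}$ be the depth-$k$ extension of $A$ by $Z=H_i$ in which every vertex of $Z^\sigma$ is joined to every prefix of $\sigma$.

Any colouring of $H_{i+1}$ uses at least $k$ colours on each copy of $A$. So we can choose, one letter at a time, a full word whose $k$ prefixes have distinct colours. Hence $\chi(H_{i+1})\ge\chi(H_i)+k$, and so $\chi(H_i)\ge ik$.

Let $L$ be an $m$-system in $H_{i+1}$, where $2(m+k)\le k^2$. By Lemma~\ref{lem:extension}(b), each $A^\sigma$ has at most $k^2$ active vertices. There are no edges between distinct copies $A^\sigma$, so three colours suffice for all active vertices. A vertex of $A^\sigma$ which is not active has no neighbour in $V(L)$ outside $A^\sigma$. Thus each component of the graph induced by the remaining vertices of $L$ lies in a single copy $A^\sigma$ or $Z^\sigma$. By Lemma~\ref{lem:extension}(a),
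\[
r_m(H_{i+1})\le3+\max\{k,\ r_{m+k}(H_i)\}.
\]

Let $\ell=\lfloor k/3\rfloor$. Since $2\ell k\le k^2$, we may apply this inequality $\ell-1$ times starting from $m=1$, which gives $r(H_\ell)\le k+3\ell\le2k$. As $\chi(H_\ell)\ge k^2/4$, we have $\chi(H_\ell)/r(H_\ell)\ge k/8$. Finally, $|H_{i+1}|\le N^{k+1}|H_i|$, so $\log|H_\ell|=O(k^2\log k)$. Thus $|H_\ell|\le n$ for some $k=\Omega(\sqrt{\log n/\log\log n})$, and we again add isolated vertices.
\end{proof}

\section{Future Work}\label{sec:future}

Theorem~\ref{thm:main} gives $h_9(p)\ge(\log p)^{1/16-o(1)}$, whereas graphs with $r(G)\le2$ are bipartite. We have not optimized the constants $9$ and $16$.

\begin{problem}
What is the least $r$ for which $h_r(p)\ge(\log p)^{\delta}$ for some $\delta>0$ and all large $p$? In particular, is it $3$?
\end{problem}

In Corollary~\ref{cor:tight} the constant $r_0$ depends on $\varepsilon$, and we do not know whether this is necessary.

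\begin{problem}
Is there a fixed $r$ such that $h_r(p)=(\log p)^{1-o(1)}$?
\end{problem}

The bounds in Theorem~\ref{thm:order} differ by a square. We expect the lower one to have the correct exponent.

\begin{conjecture}
The maximum of $\chi(G)/r(G)$ over graphs of order $n$ is $(\log n)^{1/2+o(1)}$.
\end{conjecture}

Finally, our constructions make no attempt to avoid short cycles, and one cannot in general remove $4$-cycles by passing to a subgraph of large chromatic number. The latter fact is a recent result of Kohlmeyer and Kruer; see \cite{NW}. A positive answer to the following problem would confirm another conjecture of Cameron and Clow \cite{CC}: that for some graph $H$ containing a cycle, $\chi$ is bounded in terms of $r$ on graphs with no induced copy of $H$.

\begin{problem}
Among graphs with no induced $4$-cycle, is $\chi(G)$ bounded by a function of $r(G)$?
\end{problem}

\end{document}
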